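\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\B}{{\mathsf B}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\coh}{{\rm coh}}
\newcommand{\mot}{{\rm mot}}
\newcommand{\Syn}{{\rm Syn}}
\newcommand{\El}{{\mathbf{El}}}
\newcommand{\Sm}{{\mathbf{Sm}}}
\newcommand{\Aff}{{\mathbf{Aff}}}
\newcommand{\on}{\ {\rm on}\ }
\DeclareMathOperator{\Spec}{Spec}
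\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Motivic cohomology of singular schemes via algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an explicit complex of algebraic cycles to every separated scheme of finite type over a field, over $\Z$, or over a discrete valuation ring of mixed characteristic. We prove that it computes the motivic cohomology of Elmanto--Morrow and Bouis, integrally and in all degrees, with no hypothesis on the singularities or the characteristic. This yields a spectral sequence from algebraic cycles to the non-connective $K$-theory of any such scheme, and descriptions of syntomic and derived de Rham cohomology by cycles.
\end{abstract}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation}
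The $K$-theory of a smooth variety is the abutment of a spectral sequence whose terms are Bloch's higher Chow groups \cite{Bl}. On a singular scheme these groups lead to $G$-theory instead, and they ignore nilpotent functions. Bloch and Esnault \cite{BE} introduced additive higher Chow groups as a first step toward repairing this, and the subject grew into the theory of cycles with modulus \cite{KL}, \cite{BS}. R\"ulling \cite{Ru} for fields, and Krishna and Park \cite{KP} for regular semi-local algebras $R$ essentially of finite type over a field, identified the Milnor range of the additive groups with the big de Rham--Witt forms. Gupta and Krishna \cite{GK1}, \cite{GK2} deduced that these groups compute the relative $K$-theory of $R[t]/(t^m)$, as pro-systems in $m$.

These theorems concern one kind of singularity. The question behind them is whether \emph{every} scheme has a cycle complex that is related to its $K$-theory as Bloch's complex is in the smooth case.

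We now know what such a complex should compute. Elmanto and Morrow \cite{EM} over fields, and Bouis \cite{Bo1} in general, constructed motivic complexes $\Z(q)^{\mot}(X)$ which, up to shift, are the graded pieces of a filtration on $K(X)$. Their definition glues a cdh sheaf to a graded piece of topological cyclic homology. Its relation to cycles is raised in \cite[\S 1.4]{EM}, where zero-cycles on surfaces are treated. We give a description by cycles in general.

\subsection{The main result}
Let $\Lambda$ be a field, $\Z$, or a discrete valuation ring of mixed characteristic, and let $X=\Spec A$ be of finite type over $\Lambda$. Choose a simplicial resolution $P_\bullet\to A$ by finitely generated polynomial algebras. Each $\Spec P_n$ is an affine space which contains $X$ and has faces, like a simplex. For example, if $A=\Lambda[x_1,\dots,x_d]/(f)$ with $f\neq0$, one can take the degenerate simplices
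\[
t_0+\cdots+t_n=f(x),
\]
of the kind introduced in \cite{BE}. Let $R_n$ be the Zariski localization of $P_n$ along $X$. The codimension $q$ cycles on the schemes $\Spec R_n\times\Delta^m$ which meet all faces properly form a double complex. Write $z^q(A)$ for its total complex.

We then apply the procedure by which Bass \cite{Ba} defined negative $K$-groups. Let $\B z^{q+1}(A)$ be the total complex of
\[
z^{q+1}(A)\to z^{q+1}(A[t])\oplus z^{q+1}(A[t^{-1}])\to z^{q+1}(A[t,t^{-1}]),
\]
with the middle term unshifted. Placing a cycle at $t=0$ gives a map $z^q\to\B z^{q+1}$, and we set
\[
\sZ^q(X)=\colim\bigl(z^q(A)\to\B z^{q+1}(A)\to\B^2z^{q+2}(A)\to\cdots\bigr).
\]
This is a complex of free abelian groups on subvarieties. If $X$ is not affine, we take the \v Cech complex of a finite affine cover. We write $\CH^q_{\coh}(X,n)=H_n(\sZ^q(X))$.

\begin{thm}\label{thm:main}
Let $X$ be any separated scheme of finite type over $\Lambda$. For every $q\ge0$, the cycle class map $\sZ^q(X)\to\Z(q)^{\mot}(X)[2q]$ is a quasi-isomorphism. In particular,
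\[
\CH^q_{\coh}(X,n)\xrightarrow{\ \simeq\ }H^{2q-n}_{\mot}(X,\Z(q))\qquad\text{for all } n\in\Z.
\]
\end{thm}

Behind this is a formula valid for all rings. Let $N_q$ be the left Kan extension of $\Z(q)^{\mot}[2q]$ from the principal open subsets of affine spaces over $\Lambda$.

\begin{thm}\label{thm:formula}
For every $\Lambda$-algebra $A$ and every $q\geq 0$, there is a natural equivalence
\[
\colim_k\ \B^kN_{q+k}(A)\simeq\Z(q)^{\mot}(A)[2q].
\]
\end{thm}

No Grothendieck topology appears on the left side. The delooping cannot be omitted, since $z^q(A)$ has no homology in negative degrees and so cannot account for negative $K$-groups.

Earlier cycle theories for singular varieties include those of Friedlander--Voevodsky \cite{FV} and Hanamura \cite{Ha}. They rely on resolution of singularities and are insensitive to nilpotents. J.~Park \cite{JP} proposed a theory which sees nilpotents, using cycles on formal neighborhoods. Extending Chow groups from smooth schemes by a colimit goes back to Fulton \cite{Fu}. The derived version of this colimit is the lisse motivic cohomology of \cite{EM}, which gives $\tau^{\le q}\Z(q)^{\mot}$ on local rings \cite{EM}, \cite{Bo2}.

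The two results closest to Theorem~\ref{thm:formula} recover the remaining degrees by abstract localizations. On Noetherian schemes, $\Z(q)^{\mot}$ is the pro-cdh sheafification of the lisse theory, as proposed by Kelly and Saito \cite{KS} (see \cite[Corollary C]{Bo2}). For schemes over a field, D.~Park \cite{DP} recently proved that it is obtained from the lisse theory by imposing Nisnevich descent, blow-up excision and the projective bundle formula. Theorem~\ref{thm:formula} replaces these localizations by one explicit sequential colimit, in every characteristic, and needs only open subsets of affine spaces. Both features are used in passing to actual cycles. Our proof does not use \cite{KS} or \cite{DP}.

\subsection{Applications}
Theorem~\ref{thm:main} gives a convergent spectral sequence from the groups $\CH^q_{\coh}(X,n)$ to $K_n(X)$, and a Riemann--Roch isomorphism
\[
K_n(X)_\Q\simeq\bigoplus_q\CH^q_{\coh}(X,n)_\Q
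\]
for all $n\in\Z$. It applies to $Y\times\Spec k[t]/(t^m)$ for each fixed $m$ and arbitrary $Y$, which is what additive higher Chow groups were meant to achieve. It applies equally to $\Z/p^s$. Our complex is different from the additive cycle complex, and we make no claim about the latter.

The description of de Rham--Witt forms in \cite{KP} has the following counterpart for singular schemes. The relative cycle groups of a nilpotent thickening are its relative syntomic cohomology when $p$ is nilpotent, and its relative truncated derived de Rham cohomology in characteristic zero. We also obtain a simpler cycle complex for $\A^1$-invariant motivic cohomology, without resolution of singularities. These results are in \S\ref{sec:app}.

\subsection{Outline of proofs}
A moving lemma identifies $z^q$ with $N_q$ when $\Lambda$ is local, so the main task is Theorem~\ref{thm:formula}.

The key observation is that delooping creates descent. The map $N_q\to\B N_{q+1}$ is multiplication by the class of a point of $\P^1$. Given two functions $f,g$ on $X$, this is also the class of the divisor $f=tg$ in $X\times\P^1$, which is the derived blow-up of $X$ along $(f,g)$. We show that $N$ has Gysin maps. Hence $N_q\to\B N_{q+1}$ factors through the two charts of this blow-up, and the colimit satisfies descent for them. The case $g=1-f$ gives Zariski descent. Derived blow-ups were brought into $K$-theory in \cite{KST}, and our use of Gysin maps is inspired by the duality theory of \cite{AHI}.

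The resulting topology is a derived form of Kelly's chain topology \cite{Ke}. Up to nilpotents, its local rings are valuation rings. A second use of Gysin maps shows that, after delooping, open subsets of affine spaces are as good as all smooth schemes. With finite coefficients, the theorem then reduces to a vanishing statement for valuation rings. With rational coefficients, it follows from a degree estimate.

We collect the results that we quote in \S\ref{sec:prelim}. The cycle complex and the moving lemma are in \S\ref{sec:cycles}. Descent is proved in \S\ref{sec:descent}, the passage to smooth schemes in \S\ref{sec:smooth}, and the two theorems in \S\ref{sec:proof}.

\section{Motivic cohomology and Bass delooping}\label{sec:prelim}
In this section we fix notation, recall what we need about motivic cohomology, and compute two Kan extensions by means of resolutions.

\subsection{Conventions}
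The base $\Lambda$ is as in the introduction. Schemes, algebras and products are over $\Lambda$. A scheme is \emph{elementary} if it is isomorphic to a principal open subscheme of an affine space. Let $\El\subset\Sm$ be the categories of elementary schemes and of smooth affine schemes. For $S\in\El$, let $\El_S$ be the category of principal open subschemes of affine spaces over $S$, with all $S$-morphisms. Its objects are elementary.

Let $\Aff$ be the $\infty$-category of derived affine schemes of finite presentation, and $\Aff_S$ its slice over $S$. Fiber products in $\Aff$ are derived. Presheaves take values in spectra. Complexes are regarded as spectra and graded homologically, and $|-|$ denotes geometric realization. A presheaf on $\Aff$ is extended to all animated algebras by filtered colimits. We write $F(X\on V)=\fib(F(X)\to F(X\setminus V))$ for a closed subset $V$, and $F(X\on h)$ if $V$ is the zero set of a function $h$.

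\subsection{Motivic cohomology}
Put $M_q=\Z(q)^{\mot}[2q]$. We use the following known facts.

\medskip\noindent
(M1) The $M_q$ are Nisnevich sheaves on quasi-compact quasi-separated schemes, and commute with filtered colimits of rings. They form a graded commutative algebra and satisfy the projective bundle formula. See \cite[Theorem C]{Bo1} and \cite[Theorem F]{Bo2}.

\medskip\noindent
(M2) On smooth schemes, $M_q$ is the Zariski sheafification of Bloch's complex $z^q(-,\bullet)$, by \cite[Corollary 6.4]{EM} and \cite[Theorem 6.1]{BK}. It is represented there by an oriented motivic ring spectrum \cite{Sp}, \cite{BEM}. So it is homotopy invariant and satisfies the blow-up formula. For a smooth divisor $D$ in a smooth scheme $T$ there is a purity equivalence
\[
M_q(D\times_TT')\simeq M_{q+1}(T'\on D\times_TT'),
\]
natural in the smooth $T$-scheme $T'$. Restriction to $D$ followed by the resulting Gysin map is multiplication by $c_1(\sO(D))$.

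\medskip\noindent
(M3) Let $T$ be smooth and $V\subset T$ closed of codimension $\ge q$. Then $M_q(T\on V)$ is the group of codimension $q$ cycles supported on $V$, placed in degree zero. On such groups, pull-backs and Gysin maps are the usual operations on cycles. Forgetting supports gives a map
\[
z^q(T,\bullet)\to|M_q(T\times\Delta^\bullet)|\simeq M_q(T),
\]
which is an equivalence if $\Lambda$ is a field or a discrete valuation ring. For fields see \cite{Le3}. The case of a discrete valuation ring follows from the localization sequences of the two sides for the special and generic fibers \cite{Le1}, \cite{Sp}.

\medskip\noindent
(M4) If $A$ is a local ind-smooth algebra, then $H^i_{\mot}(A,\Z(q))=0$ for $i>q$ \cite[Corollary 4.4]{Ge}. The same holds for henselian valuation rings, on which $M_q$ is by construction left Kan extended from smooth $\Z$-algebras. For every local ring $A$ and $q\ge1$, one has $H^{q+1}_{\mot}(A,\Z(q))=0$ \cite[Corollary 2.10]{Bo2}.

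\medskip\noindent
(M5) The functor $\tau_{\ge0}(M_q\otimes\Q)$ on rings is left Kan extended from smooth $\Z$-algebras \cite[Lemma 2.2]{Bo2}. By base change, its restriction to $\Lambda$-algebras is left Kan extended from $\Sm$. On $\Sm$ it equals $M_q\otimes\Q$, because regular rings have no negative $K$-groups.

\medskip\noindent
(M6) Fix a prime $p$, and let $\Syn_q=\F_p(q)^{\rm BMS}[2q]$ be the syntomic complex of the $p$-completion. It is defined on animated rings and commutes with sifted colimits \cite[Theorem 5.1]{AMMN}. There is a multiplicative map $M/p\to\Syn$ whose fibers $\Phi_q$ are cdh sheaves \cite[Theorem B]{Bo1}. We extend $M/p$ to animated rings by
\[
(M/p)(A)=(M/p)(\pi_0A)\times_{\Syn(\pi_0A)}\Syn(A).
\]
This extension commutes with filtered colimits, and $\Phi_q(A)=\Phi_q((\pi_0A)_{\rm red})$.

\medskip\noindent
(M7) The functor $\Phi'_q=\fib(\tau_{\ge q}(M_q/p)\to\Syn_q)$ on ordinary rings is \emph{rigid}, that is, it inverts $A\to A/I$ for every henselian pair $(A,I)$. Indeed, $\tau_{\ge q}(M_q/p)$ is the corresponding truncation of the Bhatt--Lurie complex $\F_p(q)^{\rm syn}[2q]$ \cite[Theorem 5.10]{Bo1}. The truncation $\tau_{<q}$ of that complex and the fiber of its map to $\Syn_q$ are both rigid, by theorems of Gabber and of \cite{AMMN}. See the proof of \cite[Proposition 2.7]{Bo2}.

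\begin{lem}\label{lem:val}
For every valuation ring $V$ and all $i>q\ge1$, one has $H^i_{\mot}(V,\Z(q))=0$.
\end{lem}
\begin{proof}
By (M1) we may assume that $V$ has finite rank, and we use induction on the rank. Fields are covered by (M4). The henselization $V^h$ is a valuation ring of the same rank. The punctured spectra of $V$ and $V^h$ are spectra of valuation rings of smaller rank. The Nisnevich Mayer--Vietoris sequence, the induction hypothesis and (M4) give the vanishing for $i>q+1$. The case $i=q+1$ is part of (M4).
\end{proof}

\subsection{The Bass construction}
Let $\A_+=\Spec\Lambda[t]$ and $\A_-=\Spec\Lambda[t^{-1}]$ be the charts of $\P^1$. The letter $C$ will run over the diagram $\A_+\leftarrow\G_m\to\A_-$, so that $\lim_C$ is a fiber product. Following \cite{Ba} and \cite{TT}, we put
\[
\B F(X)=\cofib\bigl(F(X)\to\lim\nolimits_CF(X\times C)\bigr).
\]
The functor $\B$ commutes with limits and colimits. For presheaves of complexes we use the total complex of the introduction as a model.

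A \emph{prespectrum} is a sequence of presheaves $F=(F_q)_{q\ge0}$ with maps $\sigma\colon F_q\to\B F_{q+1}$. Its \emph{delooping} is
\[
F^\infty_q=\colim_k\B^kF_{q+k},
\]
with transition maps $\B^k\sigma$. We have $\B F^\infty_{q+1}=F^\infty_q$. Let $\iota_q\colon F_q\to F_q^\infty$ be the canonical map. Then the canonical map $\B^kF_{q+k}\to F^\infty_q$ is $\B^k\iota_{q+k}$. This proves the following.

\begin{lem}\label{lem:null}
If $\iota_q$ is null as a map of presheaves for all $q\ge1$, then $F^\infty=0$.\qed
\end{lem}

Multiplication by $c_1(\sO(1))$ makes $M$ a prespectrum on ordinary rings, and $M/p$ a prespectrum on $\Aff$. By (M1), $M\simeq M^\infty$ on ordinary rings.

\subsection{Kan extensions and resolutions}
Let $N_q$ and $L_q$ be the left Kan extensions of $M_q$ to $\Aff$ from $\El$ and from $\Sm$, respectively. Both categories are stable under products with the schemes $C$. Hence $\sigma$ extends uniquely to $N$ and $L$, and we get maps of prespectra $N\to L\to M$. The second map is defined on ordinary rings, and modulo $p$ on all animated algebras.

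Let $P_\bullet$ be a simplicial algebra with realization $A$, and let $I_n=\ker(P_n\to\pi_0A)$. We put $R_n=(1+I_n)^{-1}P_n$, and let $R_n^h$ be the henselization of $P_n$ along $I_n$. The maps $P_\bullet\to R_\bullet\to R^h_\bullet$ are isomorphisms on $\pi_0$ and are ind-\'etale in each degree. Their cotangent complexes vanish, so they are weak equivalences \cite[Corollary 25.3.6.6]{SAG}. Part (2) below is known (cf.\ \cite[Appendix A]{EHKSY}).

\begin{lem}\label{lem:res}
\begin{enumerate}
\item Let $S\in\El$. A presheaf $F$ on $\Aff_S$ is left Kan extended from $\El_S$ if and only if $|F(R_\bullet)|\simeq F(A)$ for every simplicial $\sO(S)$-algebra $P_\bullet$ whose terms are filtered colimits of rings of objects of $\El_S$.
\item If the terms of $P_\bullet$ are ind-smooth, then $|M_q(R^h_\bullet)|\simeq L_q(A)$.
\end{enumerate}
\end{lem}
\begin{proof}
For the direct implication in (1) we may take $F=\Sigma^\infty_+U$ with $U=D(g)\subset\A^r_S$, since both sides commute with colimits and shifts in $F$. An element of $R_n$ is a unit exactly when its image in $\pi_0A$ is. So $U(R_\bullet)$ is the union of the components of $R_\bullet^r\simeq A^r$ on which $g$ is invertible, and this is $U(A)$. For the converse, compare $F$ with the Kan extension of its restriction, using a polynomial resolution of $A$ over $\sO(S)$.

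For (2) we must likewise show that $|U(R^h_\bullet)|\simeq U(A)$ for $U\in\Sm$. Embed $U$ in some $\A^r$ and split the normal sequence. An affine neighborhood of the zero section in the normal bundle is \'etale over $\A^r$ and retracts onto $U$. So we may assume that $U$ is \'etale over $\A^r$. Then $U(R^h_\bullet)$ and $U(A)$ are the pull-backs of $(R_\bullet^h)^r$ and $A^r$ along $U(\pi_0A)\to(\pi_0A)^r$.
\end{proof}

\begin{cor}\label{cor:closed}
Let $D\subset S$ be a closed immersion of elementary schemes, possibly with $D=S$. Then the presheaf $X\mapsto N_q(X\times_SD)$ on $\Aff_S$ is left Kan extended from $\El_S$.
\end{cor}
\begin{proof}
Let $P_\bullet$ be as in Lemma~\ref{lem:res}(1). Its terms are flat over $\sO(S)$, so $P_\bullet\otimes_{\sO(S)}\sO(D)$ computes the derived tensor product. The terms of the latter are filtered colimits of rings of elementary schemes. Their augmentation ideals are the images of the $I_n$, so their localizations are $R_n\otimes_{\sO(S)}\sO(D)$. Now apply the direct implication of Lemma~\ref{lem:res}(1) over $\Lambda$, and the converse over $S$.
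\end{proof}

Consequently, a map out of this presheaf, or a homotopy between two such maps, is the same as one on $\El_S$.

\section{The cycle complex}\label{sec:cycles}
We now define $\sZ^q(X)$ and compare it with $N^\infty_q(X)$.

\subsection{The definition}\label{sec:def}
Let $A$ be a finitely generated algebra. A \emph{resolution} of $A$ is a weak equivalence $P_\bullet\to A$ from a simplicial algebra whose terms are polynomial algebras in finitely many variables. Since $\Lambda$ is Noetherian, one is obtained by adjoining variables degree by degree.

For $T\in\El$, let $R_n^T$ be the localization of $P_n\otimes\sO(T)$ at $1+I_n\otimes\sO(T)$. An injection $[n']\to[n]$ gives a closed immersion $\Spec R^T_{n'}\to\Spec R^T_n$ of regular schemes. A \emph{face} of $\Spec R^T_n\times\Delta^m$ is the product of such a subscheme with a face of $\Delta^m$.

\begin{defn}
Let $z^q(T)_{n,m}$ be the free abelian group on the integral closed subschemes of $\Spec R_n^T\times\Delta^m$ of codimension $q$ which meet every face in codimension at least $q$. The alternating sums of the pull-backs to faces, in the two directions, make this a double complex. Its total complex is denoted by $z^q(T)$.
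\end{defn}

Thus $z^q(T)$ is the complex written $z^q(A\otimes\sO(T))$ in the introduction. It is contravariant for flat maps in $T$. Since $R_n^{T\times\A_+}/(t)=R_n^T$, the rule $Z\mapsto(Z\times\{0\},0)$ defines a chain map $\sigma\colon z^q\to\B z^{q+1}$. So $z=(z^q)$ is a prespectrum on the category of elementary schemes and flat maps.

\begin{defn}
We put $\sZ^q(P_\bullet)=z^\infty_q(\Spec\Lambda)=\colim_k\B^kz^{q+k}(\Spec\Lambda)$.
\end{defn}

Now let $X$ be separated of finite type, with a finite affine open cover $\{X_i\}$. Write $X_I=\bigcap_{i\in I}X_i$ for $I\ne\emptyset$. By induction on $|I|$, choose a resolution $P^I_\bullet$ of $\sO(X_I)$ by adjoining variables to the colimit of the $P^J_\bullet$ with $\emptyset\neq J\subsetneq I$. All maps $P_n^J\to P_n^I$ are then flat, so they induce pull-backs of cycle complexes. We let $\sZ^q(X)$ be the total complex of
\[
\bigoplus_{|I|=1}\sZ^q(P^I_\bullet)\to\bigoplus_{|I|=2}\sZ^q(P^I_\bullet)\to\cdots .
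\]
Theorem~\ref{thm:main} holds for all such choices, and so shows that they do not matter.

\subsection{A moving lemma}
Let $U$ be elementary, and let $\sF$ be a finite set of smooth closed subschemes of $U$ with $U\in\sF$. Call a cycle on $U\times\Delta^m$ \emph{good} if its support meets $F\times\Delta'$ in codimension $\ge q$ for all $F\in\sF$ and all faces $\Delta'$. The good cycles form a subcomplex $z^q_\sF(U,\bullet)$ of Bloch's complex.

Over a field, the next result is a case of the moving lemma of Bloch and Levine. Over a Dedekind base, local versions are in \cite{Le2} and \cite{Kai}. We need a global statement. Chow's method gives it, because $U$ has a compactification with flat ample boundary.

\begin{prop}\label{prop:move}
If $\Lambda$ is a field or a discrete valuation ring, then $z^q_\sF(U,\bullet)\to z^q(U,\bullet)$ is a quasi-isomorphism.
\end{prop}
\begin{proof}
We show that the quotient complex is acyclic. If $U$ has empty special fiber, we replace $\Lambda$ by its fraction field. We may assume that the residue field is infinite. Otherwise, for each prime $\ell$, take an infinite tower of finite \'etale local extensions of $\ell$-power degree. The result over its union, together with push-forward, shows that the homology of the quotient is $\ell$-primary torsion for every $\ell$. We may also assume that the members of $\sF$ are connected.

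A \emph{general} $\Lambda$-point of an affine space will mean one which lies in a prescribed dense open subset of each fiber. Such points exist, because each residue class is Zariski dense in the generic fiber. For a point $\kappa$ of $\Spec\Lambda$, put $q_\kappa=q$ if $\kappa$ is generic and $q_\kappa=q-1$ otherwise. A closed subset of a smooth scheme has codimension $\ge q-e$ if and only if it has codimension $\ge q_\kappa-e$ in each fiber. Let $e(Z)$ be the least $e\ge0$ such that the support $|Z|$ meets every $F\times\Delta'$ in codimension $\ge q-e$.

\textbf{Step 1.} Write $U=\P^r\setminus\{G=0\}$, where $G$ is a form of positive degree which is nonzero on each fiber. For general forms $G_1,\dots,G_r$ of the same degree, $\pi=(G_i/G)\colon U\to\A^r$ is finite and flat. Put $\Theta=\pi^*\pi_*-{\rm id}$. We claim that, for a given $Z\in z^q(U,m)$ and general $\pi$,
\[
e(\Theta Z)\le\max(e(Z)-1,0).
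\]

Compute $\pi^*\pi_*$ through $U\times_{\A^r}U$, in which the diagonal is open wherever $\pi$ is \'etale. This shows that a geometric point $(x,s)$ of $|\Theta Z|$ satisfies one of two conditions:
\begin{enumerate}
\item[(a)] there is $y\neq x$ with $\pi(y)=\pi(x)$ and $(y,s)\in|Z|$;
\item[(b)] $(x,s)\in|Z|$ and $\pi$ is not \'etale at $x$.
\end{enumerate}
Fix $F$ and $\Delta'$, and work in the fiber over $\kappa$. The triples $(x,y,s)\in F\times U\times\Delta'$ with $x\ne y$ and $(y,s)\in|Z|$ form a set of dimension at most $\dim F+r+\dim\Delta'-q_\kappa$. For each triple, the equation $\pi(x)=\pi(y)$ imposes $r$ independent linear conditions on $(G_i)$. So for general $\pi$ the points of type (a) have codimension $\ge q_\kappa$ in $F\times\Delta'$. A general $\pi$ is also \'etale at some point of each component of $|Z|\cap(F\times\Delta')$. So the points of type (b) form a nowhere dense subset of this intersection. This proves the claim.

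\textbf{Step 2.} Let $s^i\colon\Delta^{m+1}\to\Delta^m$ be the degeneracies, and put $\lambda_i=t_{i+1}+\cdots+t_{m+1}$. For $v\in\Lambda^r$, let $\tau$ be translation by $v$, and define
\[
h_i\colon\A^r\times\Delta^{m+1}\to\A^r\times\Delta^m,\qquad h_i(x,t)=(x+\lambda_i(t)v,\ s^i(t)).
\]
Each $h_i$ is an automorphism over $\Delta^{m+1}$ followed by a degeneracy. Hence $H=\sum_i(-1)^ih_i^*$ is defined on $z^q(\A^r,\bullet)$, and it is the usual prism homotopy between $\tau^*$ and the identity. We claim that, for a given $Y\in z^q(\A^r,m)$ and general $v$, the cycle $\pi^*\tau^*Y$ is good, and that $\pi^*HY$ is good if $\pi^*Y$ is.

Let $\Delta'$ be a face of $\Delta^{m+1}$. The map $s^i$ sends it smoothly onto a face $\Delta''$. Where $\lambda_i\neq0$, the map
\[
F\times\Delta'\times\A^r\to\A^r\times\Delta'',\qquad(x,t,v)\mapsto(\pi(x)+\lambda_i(t)v,\ s^i(t))
\]
is smooth. So for general $v$ the preimage of $|Y|$ has codimension $\ge q_\kappa$ in this part of each fiber of $F\times\Delta'$. The same argument treats $\pi^*\tau^*Y$. Where $\lambda_i=0$, the preimage of $|Y|$ lies in the preimage of $|\pi^*Y|$ under the smooth map $F\times\Delta'\to F\times\Delta''$. This proves the claim.

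\textbf{Step 3.} Let $Z\in z^q(U,m)$ have good boundary. Choose $\pi$ general for $Z$ and $\partial Z$, and put $Y=\pi_*Z$. Then $\pi^*\partial Y=\partial Z+\Theta\partial Z$ is good by Step 1. By Step 2 applied to $Y$ and $\partial Y$, the cycle $\pi^*Y$ is a boundary modulo good cycles. Thus $Z$ and $-\Theta Z$ have the same class in the homology of the quotient. We conclude by induction on $e(Z)$.
\end{proof}

\subsection{The cycle class map}
Let $X=\Spec A$, with a resolution $P_\bullet$. By (M3) and passage to the limit,
\[
z^q(T)_{n,m}\simeq\colim_VM_q(\Spec R_n^T\times\Delta^m\on V),
\]
where $V$ runs over the closed subsets meeting all faces in codimension $\ge q$. This identification is compatible with faces and with flat maps in $T$. Forget the supports, and use homotopy invariance and Lemma~\ref{lem:res}(1). We obtain a natural map
\begin{equation}\label{eqn:cl}
{\rm cl}\colon z^q(T)\to|M_q(R^T_\bullet)|\simeq N_q(X\times T).
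\end{equation}
The class $c_1(\sO(1))$ lifts to the class of the origin in $M_1(\A_+\on0)$. Multiplication by this lift sends supports $V$ to $V\times\{0\}$, and induces $Z\mapsto Z\times\{0\}$ on cycles. Hence ${\rm cl}$ is a map of prespectra.

The \emph{cycle class map} is the composite $\sZ^q(P_\bullet)\to N^\infty_q(X)\to M_q(X)$. It is compatible with the maps $P^J_\bullet\to P^I_\bullet$ of \S\ref{sec:def}. By Zariski descent for $M_q$, it is therefore defined for all separated $X$ of finite type.

\begin{cor}\label{cor:cl}
If $\Lambda$ is a field or a discrete valuation ring, then \eqref{eqn:cl} is an equivalence.
\end{cor}
\begin{proof}
Fix $n$. The complex $z^q(T)_{n,\bullet}$ is the colimit of the complexes $z^q_\sF(D(g),\bullet)$ over $g\in1+I_n\otimes\sO(T)$, where $\sF$ is the set of faces. Indeed, the finitely many components of improper intersection which disappear in the limit already disappear on some $D(g)$. By Proposition~\ref{prop:move} and (M3), this colimit is $M_q(R_n^T)$.
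\end{proof}

\section{Descent after delooping}\label{sec:descent}
In this section we show that $N^\infty$ is a sheaf for a topology much finer than the Zariski topology.

\subsection{The chain topology}
Throughout this section $S=\Spec\Lambda[f,g]$. Let $\Gamma\subset S\times\P^1$ be the blow-up of the origin, with equation $f=tg$, and let $\Gamma_C=\Gamma\cap(S\times C)$. The three schemes $\Gamma_C$ are elementary. They generate a sieve $\sU$ on $S$. A map $X\to S$ belongs to $\sU$ exactly when one of $f,g$ divides the other in $\pi_0\sO(X)$.

The \emph{chain topology} on $\Aff$ is generated by the pull-backs of $\sU$ and by the empty cover of the empty scheme. For ordinary rings it is due to Kelly \cite{Ke}. Taking $g=1-f$ gives the covers $\{D(f),D(1-f)\}$, so chain sheaves are Zariski sheaves.

The points of this topology are the animated algebras $A$ for which $\pi_0A$ is a \emph{chain ring}, that is, a nonzero ring in which one of any two elements divides the other. Such a ring is local, and its reduction is a valuation ring.

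\begin{lem}\label{lem:stalks}
Let $F$ be a presheaf on $\Aff$ and $b\in\Z$. Suppose that $F(A)$ lies in degrees $\le b$ whenever $\pi_0A$ is local, and vanishes whenever $\pi_0A$ is a chain ring. Then every map from $F$ to a chain sheaf is null.
\end{lem}
\begin{proof}
The underlying space of an object of $\Aff$ is Noetherian of finite dimension, so its Zariski topos is hypercomplete. Hence the Zariski sheafification of $F$ lies in degrees $\le b$. So does the chain sheafification, which is therefore hypercomplete. The chain topology is generated by finite families, so Deligne's theorem \cite[Theorem A.4.0.5]{SAG} applies. As all stalks vanish, the chain sheafification is zero.
\end{proof}

For presheaves $K,F$ on $\Aff_S$, let $F^K$ be the internal mapping object. For $Y\in\Aff_S$ we thus have $F^Y(X)=F(X\times_SY)$. A presheaf $F$ on $\Aff$ with $F(\emptyset)=0$ is a chain sheaf if and only if $F\simeq F^\sU$ on $\Aff_S$.

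\subsection{Descent for $N^\infty$}
The following is the key step.

\begin{prop}\label{prop:factor}
As a map of presheaves on $\Aff_S$, the map $\sigma\colon N_q\to\B N_{q+1}$ factors through the pull-back $N_q\to\lim_CN_q^{\Gamma_C}$.
\end{prop}
\begin{proof}
The Gysin map of the smooth divisor $\Gamma\subset S\times\P^1$ gives maps
\[
N_q(Y\times_{S\times C}\Gamma_C)\to N_{q+1}(Y),
\]
natural in $Y\in\El_{S\times C}$. By Corollary~\ref{cor:closed}, they extend uniquely to $Y\in\Aff_{S\times C}$. By uniqueness, the extensions over $\A_+$ and $\A_-$ restrict to the one over $\G_m$. Taking $Y=X\times C$ with $X\in\Aff_S$, we obtain a natural composite
\[
N_q(X)\to\lim\nolimits_CN_q(X\times_S\Gamma_C)\to\lim\nolimits_CN_{q+1}(X\times C)\to\B N_{q+1}(X).
\]
On $\El_S$ it is multiplication by $c_1(\sO(\Gamma))=c_1(\sO(1))$, by (M2). So it agrees with $\sigma$ on $\El_S$, and hence on $\Aff_S$ by Corollary~\ref{cor:closed}.
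\end{proof}

\begin{thm}\label{thm:descent}
Each $N^\infty_q$ is a chain sheaf. In particular, it is a Zariski sheaf.
\end{thm}
\begin{proof}
Put $F=N_q^\infty$. Since $\emptyset$ is elementary, $F(\emptyset)=0$. Let $\sG$ be the pushout of the $\Gamma_C$ in presheaves of spaces on $\Aff_S$. Let $J$ be the cofiber of $\Sigma^\infty_+\sG\to\mathbb S$, where $\mathbb S$ is the unit, and let $u\colon\mathbb S\to J$ be the canonical map.

If $X\notin\sU$, then $\sG(X)$ is empty and $u(X)$ is an equivalence. If $X\in\sU$, then $\sG(X)$ has a point and $u(X)$ is null. Hence the colimit of the $J^{\otimes n}$ along the maps $u\otimes{\rm id}$ is the cofiber of $\Sigma^\infty_+\sU\to\mathbb S$. It follows that
\begin{equation}\label{eqn:tower}
\fib(F\to F^\sU)\simeq\lim_nF^{J^{\otimes n}}.
\end{equation}

By Proposition~\ref{prop:factor}, the composite $N_q^J\to N_q\to\B N_{q+1}$ is null for every $q$. Let $K=J^{\otimes n}$. It is built from finitely many representables, so $(-)^K$ and $(-)^{J\otimes K}$ commute with colimits, as well as with $\B$. Thus $F^{J\otimes K}\to F^K$ is the colimit over $k$ of the maps
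\[
(\B^kN_{q+k}^J)^K\to(\B^kN_{q+k})^K.
\]
Each of these becomes null after one more transition map. So $F^{J\otimes K}\to F^K$ is zero on homotopy presheaves. By the Milnor sequence, the limit \eqref{eqn:tower} vanishes.
\end{proof}

\subsection{Descent for motivic cohomology}
We need the same property for the target.

\begin{lem}\label{lem:Mchain}
For every prime $p$, each $(M/p)^\infty_q$ is a chain sheaf.
\end{lem}
\begin{proof}
Let $0\subset S$ be the origin, so that $0\times\P^1\subset\Gamma$ is the exceptional divisor. For a presheaf $F$, consider the map
\begin{equation}\label{eqn:square}
F\to F^{0}\times_{\lim_CF^{0\times C}}\lim\nolimits_CF^{\Gamma_C}
\end{equation}
on $\Aff_S$. It is an equivalence for $F=\Phi_q$, by (M6), because the underlying classical schemes form an abstract blow-up square. For $F=M_q/p$, it is an equivalence on polynomial $\Lambda[f,g]$-algebras, by (M2). Hence the same is true for $F=\Syn_q$. But for $\Syn_q$ both sides commute with sifted colimits, so \eqref{eqn:square} is an equivalence everywhere. It is therefore one for $M_q/p$, and then for $(M/p)_q^\infty$.

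The right side of \eqref{eqn:square} is a finite limit of presheaves $F^Y$ with $Y\in\sU$. For these, $(F^Y)^\sU=F^{Y\times\sU}=F^Y$. Hence $F\simeq F^\sU$.
\end{proof}

\subsection{Descent for cycles}
To treat $\Lambda=\Z$, we use the Zariski case of the same argument directly on cycles. Fix a resolution as in \S\ref{sec:def}.

\begin{lem}\label{lem:MV}
For $T\in\El$ and $a\in\sO(T)$, the presheaf $z^\infty_q$ has the Mayer--Vietoris property for the cover $\{D(1-a),D(a)\}$ of $T$.
\end{lem}
\begin{proof}
Let $T'$ be elementary and flat over $T$. Given a morphism $\gamma\colon T\times\Delta^m\to\P^1$ and $Z\in z^q(T')_{n,m}$, push $Z$ forward along the graph of $\gamma$, and restrict the result to the localizations over the two charts. The restrictions meet all faces properly and agree over $\G_m$. They define an element $\gamma_*Z$ of $\B z^{q+1}(T')$. This operation commutes with faces and with flat pull-back.

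For $\gamma=0$ we get $\sigma$. For $\gamma=a/(1-a)$, the graphs over $\A_+$, $\A_-$ and $\G_m$ are $D(1-a)$, $D(a)$ and their intersection. So this $\gamma_*$ factors through the \v Cech complex of $z^q$ for the cover. The two maps are homotopic, naturally in $T'$, by
\[
Z\mapsto\sum_i(-1)^i(\gamma_i)_*(s^i)^*Z,\qquad\gamma_i=\frac{\lambda_ia}{1-\lambda_ia},
\]
with $s^i$ and $\lambda_i$ as in Proposition~\ref{prop:move}. Thus each transition map $\B^k\sigma$ factors through a presheaf with the Mayer--Vietoris property for the cover. The colimit then has this property too.
\end{proof}

\section{From elementary schemes to smooth schemes}\label{sec:smooth}
Our goal here is to show that $N^\infty\simeq L^\infty$. Write $\epsilon$ for the map $N\to M$.

\subsection{Gysin maps with supports}
For a function $h$ on $X\in\Aff$, let $V(h)$ be its derived zero locus. By Corollary~\ref{cor:closed} for $0\subset\A^1$, the purity equivalence on $\El_{\A^1}$ extends uniquely to a map
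\[
\gamma_h\colon N_q(V(h))\to N_{q+1}(X\on h),
\]
natural in $X\in\Aff_{\A^1}$.

\begin{lem}\label{lem:gysin}
The following hold, naturally in $X$.
\begin{enumerate}
\item If $h\colon X\to\A^1$ is smooth, then $\epsilon$ carries $\gamma_h$ to the purity equivalence for $M$.
\item If $u$ is a unit on $X$, then $\gamma_{uh}\simeq\gamma_h$.
\item The composite $N_q(X)\xrightarrow{\gamma_t}N_{q+1}(X\times\A_+\on t)\to\B N_{q+1}(X)$ is $\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Each assertion compares two maps whose source is left Kan extended from $\El_S$, where $S$ is $\A^1$, $\A^1\times\G_m$ and $\Spec\Lambda$, respectively. So we may check it on $\El_S$. There (1) is the definition. Part (2) follows from (1), since purity depends only on the divisor. Part (3) holds because the origin of $\P^1$ has class $c_1(\sO(1))$.
\end{proof}

\subsection{The comparison}
\begin{prop}\label{prop:smooth}
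The map $\epsilon^\infty\colon N_q^\infty(Y)\to M_q(Y)$ is an equivalence for all $Y\in\Sm$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:descent}, the assertion is Zariski local on $Y$. By the local structure of \'etale maps, we may assume that $Y=V(h)\subset U$, where $U$ is a principal open subset of $\A^d\times\A^1$, with coordinates $(x,y)$, on which $\partial h/\partial y$ is invertible. Define
\[
\pi\colon Y\times\A_+\to\A^d\times\A^1,\qquad(x,y,t)\mapsto(x,y+t).
\]
Then $h\circ\pi=tu$ for a function $u$ which restricts to $\partial h/\partial y$ at $t=0$. The affine open set $W=\pi^{-1}(U)\cap D(u)$ contains $Y\times0$. The map $\pi\colon W\to U$ is \'etale and is an isomorphism over $Y$.

Let $T\in\El$, and indicate products with $T$ by a subscript. Since $U_T$ and $U_T\setminus Y_T$ are elementary, $N$ and $M$ agree on them. Define $\rho_q$, naturally in $T$, as the composite
\begin{multline*}
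M_q(Y_T)\simeq N_{q+1}(U_T\on h)\xrightarrow{\pi^*}N^\infty_{q+1}(W_T\on t)\\
\simeq N^\infty_{q+1}(Y_T\times\A_+\on t)\to\B N^\infty_{q+1}(Y_T)=N^\infty_q(Y_T).
\end{multline*}
The first equivalence is purity, and the second is Zariski excision (Theorem~\ref{thm:descent}). The map $\epsilon^\infty\rho_q$ is the same composite with $M$ throughout. By \'etale excision, purity and the projective bundle formula, it is an equivalence. So $\epsilon^\infty$ is surjective on homotopy groups.

By Lemma~\ref{lem:gysin}(1), the composite of $\epsilon\colon N_q(Y_T)\to M_q(Y_T)$ with the first equivalence is $\gamma_h$. Naturality and Lemma~\ref{lem:gysin}(2) give $\pi^*\gamma_h\simeq\gamma_{tu}\simeq\gamma_t$. Lemma~\ref{lem:gysin}(3) now shows that $\rho_q\epsilon\simeq\iota_q$, as maps of presheaves in $T$. Apply $\B^k$ to this identity in weight $q+k$. We find that $\B^kN_{q+k}(Y)\to N^\infty_q(Y)$ factors through the map to $\B^kM_{q+k}(Y)\simeq M_q(Y)$. Every class in $\pi_*N^\infty_q(Y)$ comes from some finite stage. So $\epsilon^\infty$ is also injective on homotopy groups.
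\end{proof}

\begin{cor}\label{cor:NL}
The map $N^\infty\to L^\infty$ is an equivalence.
\end{cor}
\begin{proof}
Let $F$ be the cofiber of $N\to L$. Each $F_q$ is left Kan extended from $\Sm$, and $F^\infty_q$ vanishes on $\Sm$ by Proposition~\ref{prop:smooth}. Hence $F_q\to F_q^\infty$ is null, and Lemma~\ref{lem:null} applies.
\end{proof}

\section{The proofs of the main results}\label{sec:proof}
We compare $L^\infty$ with $M$, first rationally and then modulo each prime.

\subsection{Rational coefficients}
\begin{prop}\label{prop:Q}
For every algebra $A$, one has $L^\infty_q(A)\otimes\Q\simeq M_q(A)\otimes\Q$.
\end{prop}
\begin{proof}
Let $F=\cofib(L\to M)\otimes\Q$, a prespectrum on ordinary algebras. By (M5), each $F_q$ lies in degrees $<0$.

Up to sign, $c_1(\sO(1))$ is the Mayer--Vietoris boundary of the class of the unit $t$ in $\pi_1M_1(\G_m)$. So $\sigma\colon M_q\to\B M_{q+1}$ factors through $M_{q+1}(-\times\G_m)[-1]$. By Kan extension there is a compatible factorization for $L$, and hence one for $F$. Iterating, we see that $F_q\to\B^kF_{q+k}$ factors through $F_{q+k}(-\times\G_m^k)[-k]$, which lies in degrees $<-k$.

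The functor $\B$ raises an upper bound on degrees by at most one. So the map $\B^lF_{q+l}\to\B^{l+k}F_{q+l+k}$ is zero on $\pi_j$ as soon as $k\ge l-j$. Hence $F^\infty=0$.
\end{proof}

\subsection{Finite coefficients}
Fix a prime $p$, and let $F=\cofib(L/p\to M/p)$, a prespectrum on $\Aff$. The next lemma is the animated form of an argument in \cite[\S7]{EM} and \cite[\S2]{Bo2}.

\begin{lem}\label{lem:local}
Let $A$ be an animated algebra such that $\pi_0A$ is local, and let $A_0=(\pi_0A)_{\rm red}$. Then $F_q(A)\simeq\tau_{<q}\bigl(M_q(A_0)/p\bigr)$.
\end{lem}
\begin{proof}
Write $A=|P_\bullet|$ with $P_n$ polynomial, possibly in infinitely many variables. By Lemma~\ref{lem:res}(2), $L_q(A)=|M_q(R_\bullet^h)|$. By (M6), $\Syn_q(A)=|\Syn_q(R^h_\bullet)|$ and $\Phi_q(A)=\Phi_q(A_0)$. Hence
\[
F_q(A)\simeq\cofib\bigl(|\Phi_q(R^h_\bullet)|\to\Phi_q(A_0)\bigr).
\]
On ordinary rings there is a fiber sequence $\Phi'_q\to\Phi_q\to\tau_{<q}(M_q/p)$. Each $R_n^h$ is local and ind-smooth, so the third term vanishes on it by (M4). Each $R_n^h\to A_0$ is a henselian surjection, so $\Phi'_q(R^h_n)\simeq\Phi'_q(A_0)$ by (M7). Therefore $F_q(A)$ is the cofiber of $\Phi'_q(A_0)\to\Phi_q(A_0)$, as claimed.
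\end{proof}

\begin{prop}\label{prop:p}
For every algebra $A$, one has $L^\infty_q(A)/p\simeq M_q(A)/p$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:descent}, Corollary~\ref{cor:NL} and Lemma~\ref{lem:Mchain}, each $F_q^\infty$ is a chain sheaf. Let $q\ge1$. By Lemma~\ref{lem:local}, $F_q$ lies in degrees $<q$ on local animated algebras. By the same lemma and Lemma~\ref{lem:val}, it vanishes when $\pi_0$ is a chain ring. Lemma~\ref{lem:stalks} shows that $F_q\to F_q^\infty$ is null. So $F^\infty=0$ by Lemma~\ref{lem:null}. Finally, $(M/p)^\infty=M/p$ on ordinary rings.
\end{proof}

\subsection{Integral coefficients}
\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By Propositions~\ref{prop:Q} and \ref{prop:p}, the cofiber of $L^\infty_q(A)\to M_q(A)$ vanishes rationally and modulo every prime. So it is zero. Now apply Corollary~\ref{cor:NL}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
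Since $M_q$ satisfies Zariski descent, it suffices to show that $\sZ^q(P_\bullet)\to M_q(X)$ is an equivalence when $X$ is affine with resolution $P_\bullet$. If $\Lambda$ is a field or a discrete valuation ring, this follows from Corollary~\ref{cor:cl} and Theorem~\ref{thm:formula}.

Let $\Lambda=\Z$. Consider the map $z^\infty_q(T)\to M_q(X\times T)$, as $T$ runs over the open subsets of $\Spec\Z$. The covers of Lemma~\ref{lem:MV} generate the Zariski topology, so both sides are sheaves. On stalks we get the cycle class maps for the resolutions $P_\bullet\otimes\Z_{(p)}$ and $P_\bullet\otimes\Q$, and these are equivalences. Since $\Spec\Z$ is Noetherian of finite dimension, the map is an equivalence.
\end{proof}

\section{Applications}\label{sec:app}
In this section $X$ is separated of finite type over $\Lambda$. For a closed subscheme $Y\subset X$, use the induced cover of $Y$, and build its resolutions by adjoining variables to those of $X$ as in \S\ref{sec:def}. Restriction is then realized by a flat pull-back $\sZ^q(X)\to\sZ^q(Y)$. Let $\CH^q_{\coh}(X,Y,n)$ be the $n$-th homology of its homotopy fiber.

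\subsection{Algebraic $K$-theory}
\begin{thm}\label{thm:K}
For every closed subscheme $Y\subset X$, possibly empty, there is a convergent spectral sequence
\[
E_2^{i,j}=\CH^{-j}_{\coh}(X,Y,-i-j)\Rightarrow K_{-i-j}(X,Y).
\]
Moreover, $K_n(X,Y)_\Q\simeq\bigoplus_{q\ge0}\CH^q_{\coh}(X,Y,n)_\Q$ for all $n\in\Z$.
\end{thm}
\begin{proof}
By \cite[Theorem C]{Bo1}, the $K$-theory of a Noetherian scheme of finite dimension has a natural complete filtration with graded pieces $M_q$, which splits rationally. Apply Theorem~\ref{thm:main} to $X$ and $Y$.
\end{proof}

For affine schemes, rational coefficients and positive degrees, no delooping is needed.

\begin{prop}
Let $\Lambda$ be a field or a discrete valuation ring, and let $A\ne0$ be finitely generated. Then $K_n(A)_\Q\simeq\bigoplus_qH_n(z^q(A))_\Q$ for $n\ge1$.
\end{prop}
\begin{proof}
By Corollary~\ref{cor:cl} and the rational splitting, the right side is $\pi_n|K(R_\bullet)|_\Q$. Each $R_i$ is regular with $K_0(R_i)=\Z$. So $K(R_i)$ is the group completion of $\coprod_rBGL_r(R_i)$. Since $GL_r$ is elementary, the proof of Lemma~\ref{lem:res} gives $|GL_r(R_\bullet)|\simeq GL_r(A)$. Group completion commutes with realization, so $\pi_n|K(R_\bullet)|\simeq K_n(A)$ for $n\ge1$.
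\end{proof}

\subsection{Syntomic and derived de Rham cohomology}
\begin{thm}\label{thm:syn}
Let $p$ be a prime, and let $Y\subset X$ be defined by a nilpotent ideal.
\begin{enumerate}
\item For $n\ge q$ and $r\geq 1$, one has $H_n(\sZ^q(X)/p^r)\simeq H^{2q-n}_{\rm syn}(X,\Z/p^r(q))$.
\item If $p$ is nilpotent on $X$, then $\CH^q_{\coh}(X,Y,n)\simeq H^{2q-n}_{\rm syn}(X,Y;\Z_p(q))$ for all $n$.
\item If $\Lambda$ is a field of characteristic zero, then for all $n$,
\[
\CH^q_{\coh}(X,Y,n)\simeq H^{2q-n-1}\bigl(X,\fib(L\Omega^{<q}_{X/\Q}\to L\Omega^{<q}_{Y/\Q})\bigr).
\]
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem~\ref{thm:main}, these are statements about motivic cohomology. Part (1) is then \cite[Theorem D(4)]{Bo1}. For the others, use the cartesian square which defines $\Z(q)^{\mot}$ in \cite{Bo1}. Its cdh terms do not distinguish $X$ from $Y$. Its remaining term is $\Z_p(q)^{\rm BMS}$ in case (2). In case (3) it is the $q$-th step of the Hodge filtration on Hodge-completed derived de Rham cohomology, and the full completed complex is nil-invariant.
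\end{proof}

For example, let $X=\Spec\Z/p^s$. For $q\geq 1$, its relative syntomic cohomology lies in degrees $1$ and $2$ \cite{AKN}, and $\Z(q)^{\mot}(\F_p)$ lies in degree $1$. So the spectral sequence of Theorem~\ref{thm:K} degenerates, and
\[
K_n(\Z/p^s)\simeq\CH^{q}_{\coh}(\Z/p^s,n)\qquad\text{for }n\ge1,\ q=\lfloor n/2\rfloor+1.
\]
The right side is built from cycles on the arithmetic simplices $t_0+\cdots+t_i=p^s$.

\subsection{Homotopy invariant motivic cohomology}
Let $M^{\A}_q(X)=|M_q(X\times\Delta^\bullet)|$. This is the $\A^1$-invariant motivic cohomology of \cite{BEM}, by \cite[Theorem D(5)]{Bo1}. Over a field it is cdh-motivic cohomology. It can be computed without choosing a resolution.

Let $X\subset\A^r$ be closed. For $T\in\El$, localize $\A^r\times T\times\Delta^n$ along $X\times T\times\Delta^n$, and let $\bar z^q(T)_n$ be the group of codimension $q$ cycles on the result which meet all faces properly. This is Bloch's complex for germs of cycles along $X$. It is a prespectrum as in \S\ref{sec:def}.

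\begin{thm}
If $\Lambda$ is a field or a discrete valuation ring, then $\bar z^\infty_q(\Spec\Lambda)\simeq M_q^{\A}(X)$.
\end{thm}
\begin{proof}
Let $A=\sO(X)$. All maps below are natural in $T$ and compatible with $\sigma$, so we omit $T$. By Theorem~\ref{thm:formula}, it suffices to prove that $\bar z^q\simeq|N_q(X\times\Delta^\bullet)|$.

For a polynomial algebra $P$ with a surjection to $A$, let $P\langle n\rangle$ be the localization of $P\otimes\sO(\Delta^n)$ along $X\times\Delta^n$. Put $E(P)=|M_q(P\langle\bullet\rangle)|$. Between two such algebras there are maps over $A$ in both directions. Any two parallel maps are joined by a linear homotopy over $A$, and so induce homotopic maps on $E$. Hence $E$ inverts all these maps. Choose a resolution of $A$ with $P_0=\sO(\A^r)$. Lemma~\ref{lem:res}(1) gives
\[
|N_q(X\times\Delta^\bullet)|\simeq|E(P_\bullet)|\simeq E(P_0).
\]

As in Corollary~\ref{cor:cl}, $E(P_0)$ is computed by the double complex $w_{n,m}$ of cycles on $\Spec P_0\langle n\rangle\times\Delta^m$ which meet all faces properly. We have $w_{\bullet,0}=\bar z^q$. It remains to show that the flat pull-back $w_{\bullet,0}\to w_{\bullet,m}$ has acyclic cokernel for every $m$.

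As in Proposition~\ref{prop:move}, we may assume that the residue field is infinite. For $v\in\Delta^m(\Lambda)$, consider the maps
\[
\Delta^{n+1}\times\Delta^m\to\Delta^n\times\Delta^m,\qquad(t,y)\mapsto\bigl(s^i(t),\ (1-\lambda_i(t))y+\lambda_i(t)v\bigr).
\]
Given finitely many cycles and a general $v$, their pull-backs under these maps meet all faces properly. This follows by treating the loci $\lambda_i\ne0$ and $\lambda_i=0$ separately, exactly as in Step 2 of that proposition. The prism homotopy joins each cycle $Z$ to the pull-back of $Z|_{y=v}$, and it preserves the image of $w_{\bullet,0}$. So the cokernel is acyclic.
\end{proof}

\end{document}
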